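\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fA}{\mathbf{A}}
\newcommand{\fB}{\mathbf{B}}
\newcommand{\fC}{\mathbf{C}}
\newcommand{\fD}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ann}{Ann}

\title[Algebraically primitive subvarieties in $\cH(2g-2)$]{Higher Rank Algebraically Primitive Affine Invariant Subvarieties in $\cH(2g-2)$}
\author{Claude}
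\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in every genus, the algebraically primitive affine invariant subvarieties of rank at least $2$ in the minimal stratum $\cH(2g-2)$. We prove that the field of definition of such a subvariety is at most quadratic. By a theorem of Apisa--Aulicino, it is then a component of the stratum or the $(1,1,1,7)$-locus in $\cH(6)$. The proof shrinks an equivalence class of cylinders, turns it around the zero, and overcollapses it in each position.
\end{abstract}

\maketitle

\section{Introduction}

A translation surface is a compact Riemann surface $X$ with a nonzero holomorphic $1$-form $\omega$. The surfaces of genus $g$ on which $\omega$ has only one zero form the \emph{minimal stratum} $\cH(2g-2)$. The group $\mathrm{GL}_2^+(\bR)$ acts on each stratum, and many questions about a surface are answered by its orbit closure.

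By Eskin--Mirzakhani, Eskin--Mirzakhani--Mohammadi and Filip, an orbit closure $\cM$ is an \emph{affine invariant subvariety}: it is algebraic, and it is linear in period coordinates \cite{EM,EMM,Filip}. Its \emph{field of definition} is the smallest real field over which it is linear, and its \emph{degree} $d$ is the degree of this number field. The image of its tangent space in absolute cohomology is symplectic \cite{AEM}, of dimension twice the \emph{rank} $r$. Wright proved that $rd\le g$ \cite[Theorem~1.5]{Wfield}. When $rd=g$, the subvariety is called \emph{algebraically primitive}.

Mirzakhani was interested in the problem of classifying algebraically primitive subvarieties of rank at least $2$; it is recorded as \cite[Problem~17.6]{Wtour}. Two degrees are understood. For $d=1$, Mirzakhani--Wright showed that only components of strata and hyperelliptic loci occur \cite{MWfull}. For $d=2$, Apisa--Aulicino showed that the only example is the $(1,1,1,7)$-locus of Eskin--McMullen--Mukamel--Wright, which lies in $\cH(6)$ \cite{AA,EMMW}. We treat all remaining degrees in the minimal strata.

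\begin{thm}\label{thm:main}
Let $\cM\subset\cH(2g-2)$ be an algebraically primitive affine invariant subvariety of rank at least $2$. Then the field of definition of $\cM$ has degree at most $2$.
\end{thm}

If $d=1$, then $\cM$ has the dimension of the stratum. Together with \cite[Theorem~1.1]{AA}, this gives the classification.

\begin{cor}\label{cor:main}
An algebraically primitive affine invariant subvariety of rank at least $2$ in $\cH(2g-2)$ is either a connected component of the stratum or the $(1,1,1,7)$-locus in $\cH(6)$. Every other subvariety of rank at least $2$ in $\cH(2g-2)$ satisfies $rd<g$.
\end{cor}

Our strategy comes from the work of Saldin--Yang on rank $2$ subvarieties of $\cH(6)$ \cite{SY}, which builds on Apisa's treatment of genus three \cite{Ashort}. They degenerate an equivalence class of cylinders and constrain what is left by \emph{overcollapsing}, a technique due to Apisa \cite[Lemma~4.4]{Atri}. Both \cite{SY} and \cite{AA} then rely on a classification of cylinder rigid subvarieties of rank $1$ and rel $1$ in genus at most two. Apisa--Aulicino single out the lack of such a classification in higher genus as the obstacle to larger $d$.

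We avoid that classification by stopping just short of the boundary. A very small class can be rotated relative to the rest of the surface, and each half-turn attaches it to different cylinders. Overcollapsing must be consistent in all of these positions. For a class of simple cylinders, each position yields a graph of valence at most two whose Perron--Frobenius eigenvector lists the cylinder heights. Comparing positions leaves only the golden ratio. The trees we use to follow the rotation are modelled on the decorated trees of Gendron--Tahar \cite{GT}, and graphs of small spectral radius play a similar role in Leininger's study of Thurston's construction \cite{Lein}.

For context, McMullen classified all orbit closures in genus two \cite{McM}, and Apisa classified those of higher rank in hyperelliptic components \cite{Ahyp}. Eskin--Filip--Wright proved that each stratum contains only finitely many subvarieties of rank at least $2$ \cite{EFW}. In rank $1$ there is no bound on the degree, as regular polygons show. Lee recently classified the algebraically primitive Teichm\"uller curves in $\cH^{\mathrm{hyp}}(2g-2)$ for $g\ge5$ \cite{Lee}.

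Our arguments use the single zero throughout. For $d\ge3$ and strata with several zeros, the problem is not settled here.

\section{Horizontally Periodic Surfaces in \texorpdfstring{$\cH(2g-2)$}{H(2g-2)}}

\subsection{Preliminaries}

From now on, $\cM\subset\cH(2g-2)$ is algebraically primitive of rank $r\ge2$, with field of definition $K$ of degree $d\ge2$. We write $X$ for $(X,\omega)$. Let $T\subset H^1(X;\bC)$ be the tangent space of $\cM$, with real points $T_\bR$, and let $X+\xi$ be the surface whose periods differ from those of $X$ by $\xi\in T$. Every saddle connection is a closed loop.

Two cylinders, saddle connections or homology classes are \emph{$\cM$-parallel} if they define proportional functionals on $T$. A maximal collection of $\cM$-parallel cylinders is called a \emph{class}. We use the following known results.

\begin{enumerate}
\item[(R1)] We have $H^1(X;\bC)=\bigoplus_\iota T^\iota$, where $\iota$ runs over the embeddings of $K$. The Galois conjugates $T^\iota$ are symplectic and mutually orthogonal \cite{AEM,Wfield}.
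\item[(R2)] If a class $\fC$ has core curves $\gamma_i$ and heights $h_i$, then $\sigma_\fC=\sum h_i\gamma_i^*$ lies in $T$, so shearing and stretching $\fC$ stays in $\cM$. Some horizontally periodic surface in $\cM$ has at least $r$ horizontal classes \cite{Wcyl}. For any two classes $\fC$ and $\fD$, all cylinders of $\fC$ have the same fraction of their area in $\fD$ \cite[Proposition~3.2]{NW}.
\item[(R3)] Every horocycle orbit closure contains a horizontally periodic surface \cite{SW}.
\item[(R4)] Suppose that $X$ degenerates within $\cM$ to a possibly disconnected surface $(Y,\Sigma_Y)$, and let $V$ be the space of vanishing cycles. Then $H^1(Y,\Sigma_Y)=\Ann(V)$, compatibly with the intersection forms. Moreover, $Y$ lies in an affine invariant subvariety with tangent space $T\cap\Ann(V)$, and the image of this space in $H^1(Y)$ is symplectic \cite{MWbd,CW}, \cite[Corollary~3.5 and Lemma~3.6]{AW}.
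\end{enumerate}

\begin{lem}\label{lem:classes}
\begin{enumerate}
\item A rational homology class that vanishes on $T$ is zero.
\item Core curves of disjoint cylinders are primitive and linearly independent.
\item Every class has exactly $d$ cylinders. Their heights are linearly independent over $\bQ$ and have ratios in $K$, and their moduli are commensurable. Their core curves span all rational homology classes that are $\cM$-parallel to them.
\item The ratios of the heights, and of the circumferences, in a class are constant along any path in $\cM$ on which its cylinders persist.
\end{enumerate}
\end{lem}

\begin{proof}
A rational class that vanishes on $T$ vanishes on every $T^\iota$, which gives (1). A saddle connection crossing a cylinder is a loop that meets its core once and misses the other cores, which gives (2).

Let $\fC$ have cores $\gamma_1,\dots,\gamma_n$. By (1), the rational classes $\cM$-parallel to $\gamma_1$ embed in a one-dimensional $K$-vector space. Hence they span at most $d$ dimensions, and $n\le d$. Next, pairing with an element of $L=T\cap\operatorname{span}(\gamma_i^*)$ is a multiple of $\gamma_1$ on $T$. Since $T$ is symplectic, $L$ is the line spanned by $\sigma_\fC$.

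This line is defined over $K$, so the heights have ratios in $K$. Its $d$ conjugates are independent by (R1). Thus $n=d$ and the heights are independent over $\bQ$. Incommensurable moduli would force $\dim L>1$, by \cite[Corollary~3.4]{Wcyl}. Finally, $L$ and the functionals $\gamma_i|_T$ are locally constant, which gives (4).
\end{proof}

\subsection{Overcollapsing}

The two boundary components of a horizontal cylinder are its \emph{sides}. The saddle connections on a side are its \emph{edges}, and the places where it passes through the zero are its \emph{corners}. If $\eta\in T_\bR$ vanishes on the core curve, then $\eta$ has a primitive on the corners of each side $\Sigma$. Let $\osc_\eta(\Sigma)$ be the maximum of this primitive minus its minimum.

\begin{lem}\label{lem:osc}
Let $\fB=\{B_j\}$ be a horizontal class with heights $b_j$, and let $\eta\in T_\bR$ vanish on its cores. Then there is $\lambda\ge0$ such that, for all $j$,
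\[
\osc_\eta(\text{top of }B_j)+\osc_\eta(\text{bottom of }B_j)=\lambda b_j .
\]
\end{lem}

\begin{proof}
For small $\eps>0$, the cylinder $B_j$ persists on $X+i\eps\eta$. Its new top passes through the corners where the primitive is minimal, and its new bottom through those where it is maximal. So the heights of $B_j$ on $X+i\eps\eta$ and $X-i\eps\eta$ add up to $2b_j$ minus $\eps$ times the left-hand side. Both heights are proportional to $b_j$, by Lemma~\ref{lem:classes}(4).
\end{proof}

Now let $X$ be horizontally periodic, with distinct horizontal classes $\fA$ and $\fB$. Shear $\fA$ so that $\overline\fA$ contains no vertical saddle connection. Collapsing $\fA$ then causes no degeneration, and produces a horizontally periodic surface $X_0=X-i\sigma_\fA$ in $\cM$. To \emph{overcollapse} $\fA$ is to continue slightly past $X_0$.

The \emph{depth} $\delta(\Sigma)$ of a side $\Sigma$ of $\fB$ is the greatest length of a vertical segment in $\overline\fA$ from $\Sigma$ to the zero, or $0$ if there is none. Each such segment gives a new corner of $\Sigma$ on $X_0$, where $\osc_{\sigma_\fA}(\Sigma)=\delta(\Sigma)$. Lemma~\ref{lem:osc} therefore gives
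\begin{equation}\label{eq:attack}
\delta(\text{top of }B_j)+\delta(\text{bottom of }B_j)=\lambda b_j .
\end{equation}
This is our form of the overcollapsing equations of \cite{Atri,SY}.

\subsection{Diagrams and Half-Turns}

\begin{defn}
A \emph{diagram} is a horizontally periodic surface in $\cM$ with $r$ horizontal classes. Its \emph{tree} $\cT$ has the sides as vertices, and each horizontal saddle connection joins the two sides on which it lies.
\end{defn}

There are at most $g=rd$ disjoint cylinders, so no surface has more than $r$ horizontal classes, and diagrams exist by (R2). The graph $\cT$ is connected, as one sees by walking around the zero. It has $2g$ vertices and $2g-1$ edges, so it is indeed a tree. Each side is homologous to the sum of its edges. Summing these relations gives:
\begin{equation}\label{eq:tree}
\begin{gathered}
\text{an edge $e$ is homologous to the sum of the sides in one component of $\cT-e$,}\\
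\text{with tops and bottoms counted with opposite signs.}
\end{gathered}
\end{equation}

For each horizontal class $\fC$, let $u_\fC$ be the functional on $T$ given by one of its cores, and put $u=(u_\fC)$. Since $u_\fC$ is dual to a multiple of $\sigma_\fC$, these $r$ functionals are independent, and the $\sigma_\fC$ span their common kernel. By \eqref{eq:tree}, the edge lengths are linear in $u$. We may thus move $u$ freely in the \emph{cone} where all of them are positive, and shear and stretch each class, without leaving $\cM$.

Consider the finitely many nonzero sums of cores with coefficients in $\{0,\pm1\}$. Their kernels in $u$-space are the \emph{walls}. We call $\eta\in T_\bR$ \emph{generic for $\fC$} if $\eta(u_\fC)=0$ and $\eta$ lies on no other wall. In that case, the boundary saddle connections of $\fC$ on $X+i\eps\eta$ are all $\cM$-parallel to $\fC$.

Suppose that a point $u^*$ in the closure of the cone lies on exactly one wall $\{\varphi=0\}$, where $\varphi>0$ on the cone. An edge is \emph{short} if its length vanishes at $u^*$, and \emph{long} otherwise. A \emph{gap} is the string of short edges, possibly empty, between two consecutive long edges of a side.

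\begin{lem}\label{lem:halfturn}
Let $u$ move along a path close to $u^*$, with $\operatorname{Im}u$ a nonnegative multiple of a fixed real vector, so that $\varphi$ passes from the positive to the negative real axis through the upper half-plane. If the cylinders are tall enough, this is realized by a path in $\cM$ on which they all persist. The path ends at a diagram with the same long edges, in which the gaps have moved as follows. For each long edge $e$,
\begin{itemize}
\item the gap just right of $e$ on the side above $e$ moves to the side below $e$, just right of $e$;
\item the gap just left of $e$ on the side below $e$ moves to the side above $e$, just left of $e$.
\end{itemize}
For the lower half-plane, exchange ``above'' and ``below''.
\end{lem}

\begin{proof}
Lift the path $u$ to a path in $T$, and draw each side as a periodic broken line with the resulting edge vectors. The short edges point in the direction $\theta=\arg\varphi$. The slopes of the long edges are $O(\operatorname{Im}\varphi)$, which is much smaller than $\sin\theta$. Hence the broken lines are embedded for $\theta<\pi$. A side with no long edge is a straight line in the direction $\theta$.

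Adding large multiples of the $\sigma_\fC$ keeps the two lines of each cylinder far apart, so that they bound a flat annulus. Gluing these annuli gives a path in the stratum with periods in $T$, hence a path in $\cM$.

The annulus above $e$ has angle about $\pi-\theta$ where $e$ meets the gap on its right. The same holds for the annulus below $e$ and the gap on its left. As $\theta\to\pi$, these two gaps fold onto the two ends of $e$ and become glued to the opposite annuli. No saddle connection shrinks to a point. So the path converges in the stratum to the folded surface, which is the diagram described.
\end{proof}

We call this operation a \emph{half-turn}.

\begin{defn}
A class $\fA$ is \emph{small} in a diagram if $u^*$ can be chosen on the wall $u_\fA=0$. In that case, the \emph{pieces} are the components of the subgraph of $\cT$ formed by the long edges and the sides not belonging to $\fA$. A short edge is a \emph{gate} if it joins a side of $\fA$ to a piece, and a \emph{bridge} if it joins two pieces. Another class $\fB$ \emph{meets} $\fA$ if some piece has a gate and contains a side of $\fB$.
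\end{defn}

When $\fA$ is small, all edges of $\fA$ are short, and short edges lie in the span of the cores of $\fA$. By \eqref{eq:tree} and Lemma~\ref{lem:classes}(2), no short edge separates the two sides of a cylinder outside $\fA$. Hence each such cylinder lies in a single piece. Some class meets $\fA$, since $\cT$ is connected.

A half-turn about $u_\fA=0$ rotates $\fA$ rigidly by $\pi$, keeps it small, and preserves the pieces. By Lemma~\ref{lem:halfturn}, it moves every gap of a piece one step along the contour of that subtree. A tree has a single contour, so we obtain the principle on which the paper rests:
\begin{equation}\label{eq:rotate}
\text{repeated half-turns bring any gate onto any side in its piece.}
\end{equation}

A cylinder is \emph{simple} if each of its sides has one edge, and a class is \emph{simple} if all of its cylinders are.

\begin{lem}\label{lem:shrink}
Let $\fA$ be a horizontal class of a diagram $X$, and let $\eta$ be generic for $\fA$. Then $X$ can be deformed in $\cM$ to a diagram in which $\fA$ is small. If $\fA$ is simple on $X+i\eps\eta$ for small $\eps>0$, then it can be taken to be simple in this diagram.
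\end{lem}

\begin{proof}
Make the cylinders tall. Move $u$ along a generic segment, keeping all circumferences positive, toward a generic point of the wall $u_\fA=0$. The segment meets finitely many other walls, one at a time. Whenever it leaves the current cone, cross the wall by a half-turn, using the half-plane given by the sign of $\eta(\varphi)$. In the last diagram $X'$, the class $\fA$ is small.

By Lemma~\ref{lem:halfturn}, the shifted segment $u+i\eps\eta$ is realized by a path from $X+i\eps\eta$ to $X'+i\eps\eta$ on which $\operatorname{Im}\omega$ is constant. Such a path preserves the horizontal cylinders together with their edges. On $X'$ the edges of $\fA$ are short, so $\eta$ vanishes on them, and they are also the edges of $\fA$ on $X'+i\eps\eta$.
\end{proof}

\subsection{Simple Classes}

A simple cylinder is \emph{isolated} if neither of its edges lies on a second side in its class. This property survives small deformations. In a simple class every cylinder is isolated, by Lemma~\ref{lem:classes}(2).

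The first step in the next proof is the argument of \cite[Lemma~3.6]{SY}, which derives from the Cylinder Degeneration Dichotomy of \cite{AW}.

\begin{lem}\label{lem:align}
Let $\fC$ be a horizontal class whose edges are all $\cM$-parallel to $\fC$. If $\fC$ contains an isolated cylinder $P$, then $\fC$ is simple and its cylinders have equal moduli. After a shear, each of them contains a vertical saddle connection, and these are $\cM$-parallel to one another.
\end{lem}

\begin{proof}
If $\eta\in T_\bR$ vanishes on the cores of $\fC$, then it vanishes on the edges and changes the heights proportionally. So it agrees on $H_1(\overline\fC)$ with a multiple of $\sigma_\fC$. Thus the restriction of $T$ to $H_1(\overline\fC)$ is spanned by $\operatorname{Re}\omega$ and $\sigma_\fC$. In particular, all vertical saddle connections in $\overline\fC$ are $\cM$-parallel.

We claim that, for every shear, if $\overline\fC$ contains a vertical saddle connection then so does $P$. Suppose not, and collapse $\fC$. The vanishing cycles $V$ lie in $H_1(\overline\fC)$, and $\sigma_\fC\notin\Ann(V)$. As $P$ is isolated, it meets no vertical saddle connection of $\overline\fC$. Its core therefore survives on the limit as an absolute cycle with nonzero period, and it follows that $T'=T\cap\Ann(V)$ has codimension exactly one in $T$.

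Since $\dim T'$ is odd, some nonzero $\rho\in T'$ is orthogonal to $T'$. By (R4), $\rho$ vanishes on the absolute cycles of the limit, and in particular on the core of $P$. Then $\rho$ is also orthogonal to $\sigma_\fC$, hence to all of $T$. This contradicts (R1) and proves the claim.

The shears for which $P$ contains a vertical saddle connection form a coset of $(c_P/h_P)\bZ$, where $c$ and $h$ denote circumference and height. Suppose that $Q\in\fC$ has a side with more than one edge, and let $e$ be one of them. Then $Q$ has two crossing saddle connections that differ by $e$, and two that differ by its core. Each is vertical for some shear, so $|e|/h_Q$ and $c_Q/h_Q$ both lie in $(c_P/h_P)\bZ$. By Lemma~\ref{lem:classes}(1), $e$ is homologous to a rational multiple of the core, with coefficient strictly between $0$ and $1$. This is impossible because the core is primitive.

Hence $\fC$ is simple, and the claim applies to each of its cylinders. They all have the same coset of shears, and the lemma follows.
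\end{proof}

We now give two ways of producing an isolated cylinder.

\begin{lem}\label{lem:alone}
Let $\fA$ be small in a diagram $X$, and suppose that some piece contains exactly one cylinder $P$ of a class $\fB$. If $\eta$ is generic for $\fB$, then $\fB$ is simple on $X+i\eps\eta$.
\end{lem}

\begin{proof}
An edge of $P$ on $X+i\eps\eta$ is homologous to a string of edges on a side $\Sigma$ of $P$ on $X$. By \eqref{eq:tree}, it is a signed sum of the sides in some branches of $\cT-\Sigma$. Every other cylinder of $\fB$ lies in another piece, hence in a single branch, so its two sides cancel. The edge also lies in the span of the cores of $\fB$. It is therefore homologous to the core of $P$, and $P$ is simple.

If this edge lay on a second side of $\fB$, it would already be a long edge of $X$. It would join the two sides of $P$ and be the only edge on both, which is absurd. So $P$ is isolated, and Lemma~\ref{lem:align} applies.
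\end{proof}

\begin{lem}\label{lem:over}
Let $\fA$ be small in a diagram $X$, and let $\fB$ meet $\fA$. Then the cylinders of $\fB$ have equal moduli, and there is a diagram in which $\fB$ is small and simple.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:classes}(4), \ref{lem:shrink} and \ref{lem:align}, it suffices to find a diagram $X'$ to which $\fB$ persists, and $\eta'$ generic for $\fB$, such that $\fB$ has an isolated cylinder on $X'+i\eps\eta'$. By Lemma~\ref{lem:alone}, we may assume that every piece containing a cylinder of $\fB$ contains at least two. Choose $\zeta\in T_\bR$ with $\zeta(u_\fA)=1$ and $\zeta(u_\fC)=0$ for all other horizontal classes $\fC$.

\smallskip
\emph{Step 1.} Write $A\to A'$ if the top of $A\in\fA$ shares an edge with the bottom of $A'\in\fA$. We show that this directed graph has no cycle.

Using \eqref{eq:rotate}, put a gate on a side of $\fB$. Then Lemma~\ref{lem:osc} holds for $\zeta$ with $\lambda>0$. By \eqref{eq:tree}, the value of $\zeta$ on any edge of $\fB$ is an integer combination of its values on gates and bridges. Since the $\lambda b_j$ are independent over $\bQ$, the gates and bridges span at least $d$ dimensions in rational homology. So they span the same space as the cores of $\fA$. A directed cycle would give a closed curve that misses all gates and bridges but has nonzero intersection with a core of $\fA$, which is impossible.

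\smallskip
\emph{Step 2.} We arrange that some $Q\in\fB$ has positive depth on both sides.

Define the depth of a gate as for a side. Shear $\fA$ generically, so that some gate in a piece containing a cylinder of $\fB$ has positive depth. Take the deepest gate in such pieces, and let $P,Q\in\fB$ lie in its piece, with $Q$ taller than $P$. Bring this gate onto $P$ by \eqref{eq:rotate}. By \eqref{eq:attack}, the two depths of $Q$ add up to more than the depth of this gate. Hence both are positive.

\smallskip
\emph{Step 3.} We overcollapse $\fA$.

Suppose that two vertical segments realize the depth of a side $\Sigma$ of $Q$. By Step~1, neither crosses a cylinder twice. The heights of $\fA$ are independent over $\bQ$, so the two segments cross the same cylinders, and by Step~1 they do so in the same order. Since $\cT$ is a tree, they also cross the same edges and start on the same gate. Together with the part of this gate between them, they form a loop with nonzero period that is homologous to a combination of edges of $\fA$. So $\zeta$ is nonzero on this loop.

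Let $X_0$ be the result of collapsing $\fA$, and put $\eta=-\sigma_\fA+s\zeta$ with $s>0$ small. By the previous paragraph, the primitive of $\eta$ has a unique minimum on the top of $Q$ and a unique maximum on its bottom. Both sides have other corners as well. Thus, on $X_0+i\eps\eta$, each side of $Q$ is a single saddle connection that is not an edge of $X_0$. Hence $Q$ is isolated there. The $r-1$ remaining classes are still horizontal, and they no longer cover the surface.

By (R3), the horocycle orbit of this surface accumulates on a horizontally periodic surface. The $r-1$ classes appear on it with the same areas, so it has a further class and is a diagram. A nearby point of the orbit has the form $X'+i\eta'$, where $X'$ is a diagram and $\eta'(u_\fB)=0$. The cylinder $Q$ is isolated on $X'+i\eta'$, and remains so if we perturb $\eta'$ to be generic for $\fB$ and scale it down.
\end{proof}

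Applying Lemma~\ref{lem:shrink} to any class of any diagram, and then Lemma~\ref{lem:over}, we obtain the following.

\begin{prop}\label{prop:simple}
There is a diagram in $\cM$ with a class that is both small and simple.
\end{prop}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The Attack Graph}

Fix a diagram in which $\fA$ is small and simple, and a class $\fB$ that meets $\fA$. Each of these classes has equal moduli, by Lemmas~\ref{lem:align} and \ref{lem:over}. Let $a=(a_i)$ and $b=(b_j)$ be their vectors of heights, and stretch $\fB$ so that $\max a_i=\max b_j$.

Each $A_i\in\fA$ has two gates, its top and its bottom, and both have depth $a_i$. Two gates have the same \emph{type} if both are tops or both are bottoms. Half-turns preserve this relation. Gates on opposite sides of a cylinder of $\fB$ have opposite types, and conversely.

A gate is \emph{active} if it is the deepest gate on a side of $\fB$. The \emph{attack graph} $G$ has the cylinders of $\fA$ and $\fB$ as vertices, with one edge for each active gate. It changes under half-turns.

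\begin{lem}\label{lem:graph}
If $G$ has an edge, then $\fA$ and $\fB$ have the same set of heights, and one of the following holds.
\begin{enumerate}
\item Each component of $G$ is a double edge between two cylinders of equal height.
\item There is $m\ge1$ such that each component is a path with $m$ cylinders from each class. In each class their heights are $ts_1<\dots<ts_m$, where $s_n=\sin\frac{n\pi}{2m+1}$ and $t$ depends on the component. The cylinder of \emph{index} $n$, that is, of height $ts_n$, is adjacent to the one of index $\min(n+1,m)$ and, if $n>1$, to the one of index $n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N_{ji}$ be the number of edges between $B_j$ and $A_i$. By \eqref{eq:attack}, $Na=\lambda b$ with $\lambda>0$. The $b_j$ are independent over $\bQ$, so $N$ is invertible.

Scale $a$ and $b$ temporarily to have entries in $K$. For $\iota\ne\mathrm{id}$, the class $\sigma_\fA^\iota$ is orthogonal to $\omega$ by (R1). The circumferences of $\fA$ are proportional to $a$, so this says that $a^\iota\cdot a=0$. Hence the $d-1$ vectors $a^\iota$ span $a^\perp$, and likewise for $b$. Since $Na^\iota=\lambda^\iota b^\iota$, the matrix $N$ maps $a^\perp$ into $b^\perp$. Therefore $N^{\mathsf T}b$ is a positive multiple of $a$.

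It follows that $(a,\kappa b)$ is a positive eigenvector of the adjacency matrix of $G$, for some $\kappa>0$. All components of $G$ thus have the same spectral radius. Each is a path or a cycle, since no vertex has valence above two. Each has equally many cylinders from the two classes, since $N$ is invertible.

A cycle has spectral radius $2$ and a constant positive eigenvector. Heights in a class are distinct, so a cycle must be a double edge. A path with $2m$ vertices has spectral radius $2\cos\frac{\pi}{2m+1}$ and eigenvector $(s_1,\dots,s_{2m})$, where $s_n=s_{2m+1-n}$. In both cases $a$ and $\kappa b$ have the same entries, so $\kappa=1$.
\end{proof}

By \eqref{eq:rotate}, $G$ has an edge in some position, so every piece containing a cylinder of $\fB$ has a gate. We also note a consequence of \eqref{eq:tree}:
\begin{equation}\label{eq:bridge}
\text{if each $A_i$ has both gates in the same piece, then there is only one piece.}
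\end{equation}
Indeed, the sides of $\fA$ are leaves of $\cT$, so a second piece would require a bridge, and this bridge would be null-homologous.

There are two possibilities.
\begin{itemize}
\item \textbf{Case A:} Every piece that contains a cylinder of $\fB$ contains at least two.
\item \textbf{Case B:} Some piece contains exactly one cylinder of $\fB$.
\end{itemize}

\subsection{Treating Case A}

Let $\phi=2\cos(\pi/5)$ be the golden ratio.

\begin{prop}\label{prop:A}
In Case A, $d=2$.
\end{prop}

\begin{proof}
Let $P$ be the cylinder of least height in $\fB$, let $U$ be its piece, and let $Q$ be any other cylinder of $\fB$ in $U$. Take a deepest gate $e$ in $U$ and bring it onto $P$ by \eqref{eq:rotate}. It is then active.

If $G$ consisted of double edges, the depth of $e$ would be the height of $P$, and $Q$ would have a deeper gate. So the components of $G$ are paths. The cylinder $P$ has index $1$ in the component with the least parameter $t$, and $e$ has depth $ts_{\min(2,m)}$. Say that $Q$ has index $n$ in a component with parameter $t'\ge t$. Then $U$ has a gate of depth $t's_{\min(n+1,m)}$, and this is at most the depth of $e$. Hence $t'=t$ and $\min(n+1,m)=\min(2,m)$. Since $Q\ne P$, we get $n=m=2$.

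So $P$ and $Q$ are the only cylinders of $\fB$ in $U$, and their heights have ratio $\phi$. Let $A_P,A_Q\in\fA$ be the cylinders with the same heights as $P,Q$. Their component of $G$ is the path
\[
P\;-\;A_Q\;-\;Q\;-\;A_P .
\]
Both gates of $A_Q$ lie in $U$, and $e$ is one of them. The other one lies on $Q$, and a gate of $A_P$ lies on the opposite side of $Q$. This gate of $A_P$ therefore has the same type as $e$. Repeating the argument with the other gate of $A_Q$ in place of $e$ shows that both gates of $A_P$ lie in $U$.

No gate in $U$ is deeper than $\phi$ times the height of $P$. Hence, in every position where $G$ has an edge, its components are double edges or paths with $m\le2$. In each of these cases $\{P,Q,A_P,A_Q\}$ is a union of components. We may discard these four cylinders and repeat the argument with the remaining cylinder of least height in $\fB$.

In the end, every piece containing a cylinder of $\fB$ contains exactly two, and every $A_i$ has both gates in one piece. By \eqref{eq:bridge} there is only one piece, so $d=2$.
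\end{proof}

\subsection{Treating Case B}

We first show that the rank can be lowered without leaving the minimal strata.

\begin{prop}\label{prop:reduce}
In Case B, if $r\ge3$, then $\cH(2(g-d)-2)$ contains an algebraically primitive affine invariant subvariety of rank $r-1$ and degree $d$.
\end{prop}

\begin{proof}
Put a gate on a side of $\fB$. By Lemma~\ref{lem:align}, the cylinders of $\fA$ are crossed by $\cM$-parallel saddle connections $v_1,\dots,v_d$. Let $\rho\in T_\bR$ be symplectically dual to $v_1|_T$. Then $\rho(u_\fB)=0$ and $\rho(u_\fA)\ne0$. So Lemma~\ref{lem:osc} holds for $\fB$ and $\rho$ with $\lambda>0$.

Choose $\eta$ generic for $\fB$ and close to $\rho$. On both surfaces $X\pm i\eps\eta$, the class $\fA$ is still simple, and $\fB$ is simple by Lemma~\ref{lem:alone}. Let $v^\pm$ cross $B_1$ upward on these two surfaces. Their endpoints are opposite extreme corners for $\rho$, so
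\[
\rho(v^-)-\rho(v^+)=\lambda b_1>0 .
\]
Choose the sign for which $\rho(v^\pm)\neq0$. On that surface, Lemma~\ref{lem:align} gives $\cM$-parallel saddle connections $v_1',\dots,v_d'$ crossing the cylinders of $\fB$, and $\rho(v_1')\ne0$.

Collapse $\fA$ along the $v_i$ and $\fB$ along the $v_j'$. The limit $Y$ is obtained by deleting $2d$ simple cylinders and gluing the two edges of each. It is connected, because the cores are independent. The vanishing cycles form the $2d$-dimensional span $V$ of the $v_i$ and $v_j'$.

On $T$, the space $V$ restricts to the plane spanned by $v_1$ and $v_1'$. This plane is symplectic because $\rho(v_1')\neq0$, and by conjugation the same holds on each $T^\iota$. Counting dimensions, we find
\[
\Ann(V)=\bigoplus_\iota\bigl(T^\iota\cap\Ann(V)\bigr),
\]
where each summand is symplectic of dimension $2r-2$. By (R4), the intersection form on $H^1(Y,\Sigma_Y)$ is nondegenerate. Hence $Y$ has a single singularity and genus $g-d$. The boundary subvariety has tangent space $T\cap\Ann(V)$, which is defined over $K$ and has $d$ distinct conjugates. So it has degree $d$ and rank $r-1$.
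\end{proof}

It remains to consider rank $2$, where $\fA$ and $\fB$ are the only horizontal classes. A piece containing just one cylinder then consists of its two sides and a single long edge.

\begin{lem}\label{lem:all}
In Case B, if $r=2$, then every piece contains exactly one cylinder.
\end{lem}

\begin{proof}
Let $B_0$, of height $b_0$, be alone in its piece, and let $\ell$ be its long edge. Suppose that another piece contains several cylinders. Then two distinct cylinders $P,Q\in\fB$ share a long edge $e$.

Shear $\fB$ so that the two copies of $\ell$ on $B_0$ are vertically aligned. They then determine a vertical cylinder $D_0$ of width $|\ell|$ and circumference $b_0$. Let $\fD=\{D_l\}$ be its class. Since $D_0$ misses $\fA$, so does every $D_l$, by (R2). The cores of $\fD$ thus have zero algebraic intersection with the short edges, and being vertical, they do not cross them. In particular, only $D_0$ meets $B_0$.

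By (R2), $\fD$ covers the fraction $|\ell|/c(B_0)$ of each cylinder of $\fB$, where $c$ denotes circumference. This fraction tends to $1$ as $u_\fA\to0$. So, for $u_\fA$ small enough, some $D_l$ crosses $e$, and hence crosses both $P$ and $Q$.

Let $I_{jl}$ be the number of times that $D_l$ crosses $B_j$. The circumference of $D_l$ is $\sum_j I_{jl}b_j$. The moduli of $\fD$ are commensurable, so the width of $D_l$ is $q_l|\ell|/b_0$ times its circumference, for some rational $q_l>0$. The part of the core of $P$ covered by $\fD$ has length $|\ell|\,c(P)/c(B_0)=|\ell|\,b_P/b_0$. Therefore
\[
\sum_j\Bigl(\sum_l q_lI_{Pl}I_{jl}\Bigr)b_j=b_P .
\]
The coefficient of $b_Q$ on the left is positive. This contradicts the independence of the heights over $\bQ$.
\end{proof}

\begin{prop}\label{prop:B}
Case B does not occur when $r=2$.
\end{prop}

\begin{proof}
Number the cylinders so that $a_j=b_j$ and $a_1<\dots<a_d$. By Lemma~\ref{lem:all}, there are $d$ pieces $U_j$, where $U_j$ contains $B_j$, and so there are $d-1$ bridges. Each side of $B_j$ consists of one long edge $\ell_j$ and a string of gates and bridges. The two strings have the same length $w_j>0$. Lemma~\ref{lem:osc}, applied to a deformation that changes $u_\fA$ and fixes $u_\fB$, shows that $w_j$ is proportional to $b_j$.

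Both gates of $A_d$ are active, so $G$ does not consist of paths with $m=1$. It does not consist of double edges either, by \eqref{eq:bridge}. So its components are paths with $m\ge2$, and the two gates of $A_d$ lie in different pieces. These gates have equal length, while the $w_j$ are distinct. Hence one of them is not both the first and the last edge of its string.

Now increase $u_\fA$. The circumferences of $\fB$ and the $w_j$ are both proportional to $b$, so all the $\ell_j$ vanish on the same wall. Relative to this wall, the $\ell_j$ are short and the gates and bridges are long. Cross it by a half-turn.

For one choice of half-plane, Lemma~\ref{lem:halfturn} moves $\ell_j$ across the last edge of the bottom string of $B_j$ and the first edge of its top string. For the other choice, ``first'' and ``last'' are exchanged. We say that these two edges are \emph{hit} by $\ell_j$. Choose the half-plane so that at most one gate of $A_d$ is hit. There are $2d$ hits and the bridges account for at most $2(d-1)$ of them, so some gate is hit.

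In the new diagram, a side of $\fA$ whose gate was hit by $\ell_j$ has two edges: $\ell_j$ and the rest of the gate. The other sides of $\fA$ still have one edge. Let $\eta\in T_\bR$ satisfy $\eta(u_\fA)=0$ and $\eta(u_\fB)\ne0$. Then $|\eta(\ell_j)|$ is proportional to $b_j$, and Lemma~\ref{lem:osc} for $\fA$ gives $\lambda>0$ such that
\[
\lambda a_i=\sum_{\text{hits of a gate of }A_i\text{ by }\ell_j} b_j\qquad\text{for all }i .
\]
Taking $i=d$ gives $\lambda\le1$, and taking $i=1$ gives $\lambda\ge1$. By independence over $\bQ$, a gate of $A_i$ is hit by $\ell_i$. Thus, in the original diagram, each $A_i$ has a gate in $U_i$.

A cylinder of $\fA$ with index $n$, where $1<n<m$, has its two gates on the cylinders of indices $n-1$ and $n+1$. It then has no gate in its own piece, so no such $n$ exists and $m=2$.

Consider a component $P-A_Q-Q-A_P$ of $G$, in the notation of Proposition~\ref{prop:A}. The gates of $A_Q$ and $A_P$ that are active on $Q$ have opposite types. Their remaining gates therefore have opposite types too. Both of these lie on $P$: the first is active there, and the second is the gate of $A_P$ in its own piece. So $P$ has an active gate on each side. This is a contradiction, since $P$ has valence one in $G$.
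\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for some degree $d\ge3$. Among the counterexamples of degree $d$, in all genera, choose $\cM$ of least rank $r\ge2$. By Proposition~\ref{prop:simple}, $\cM$ contains a diagram with a small simple class $\fA$. Let $\fB$ be a class that meets it.

Proposition~\ref{prop:A} excludes Case A. In Case B, Proposition~\ref{prop:B} shows that $r\ge3$, and Proposition~\ref{prop:reduce} then gives a counterexample of rank $r-1$. This contradicts the choice of $\cM$.
\end{proof}

\end{document}
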